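\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bj}{\mathbf j}

\title{Sets homogeneous under analytic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A subset of a real-analytic manifold is \emph{analytically homogeneous} if its germs at any two of its points are related by a local real-analytic diffeomorphism of the ambient manifold. We prove that every locally closed, analytically homogeneous set is a real-analytic submanifold. This settles the analytic case of a conjecture of Skopenkov. It extends a theorem of Della Sala on biholomorphically homogeneous plane curves to all dimensions and codimensions, and to arbitrary real-analytic transformations.
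\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a subset of a real-analytic manifold $W$. We call $Z$ \emph{analytically homogeneous} if, given $p,q\in Z$, one can find a real-analytic diffeomorphism $\psi$ from a neighborhood $U$ of $p$ in $W$ onto a neighborhood of $q$, with $\psi(p)=q$ and $\psi(Z\cap U)=Z\cap\psi(U)$. Nothing is assumed about the dependence of $U$ and $\psi$ on the two points. Submanifolds are understood to be embedded and of constant dimension. We prove:

\begin{theorem}\label{main}
A locally closed subset of a real-analytic manifold is analytically homogeneous if and only if it is a real-analytic submanifold.
\end{theorem}

For diffeomorphisms of finite smoothness the answer is known.

\begin{theorem}[\cite{RSS}, \cite{Wi}]\label{smooth}
Let $k\geq1$ be an integer. A locally closed subset of a $C^k$ manifold which is homogeneous under local $C^k$ diffeomorphisms is a $C^k$ submanifold.
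\end{theorem}

The case $k=1$ is due to Repov\v s, Skopenkov and \v S\v cepin \cite{RSS}. Skopenkov \cite{Sk} gave a shorter proof and conjectured the statement for $k\geq 2$ and for the analytic category. Wilkinson \cite{Wi} proved the first of these conjectures; Theorem \ref{main} is the second.

The closest earlier work in the analytic category is that of Della Sala. He proved in \cite{De} that a smooth curve in $\C$ which is homogeneous under local biholomorphisms is real-analytic, and obtained the same conclusion for plane curves and certain other groups of germs, such as affine maps and shears. His proof requires the isotropy group of a nowhere analytic curve to have at most two elements, which fails for general analytic germs \cite{De2}. In \cite{De3} he uses prolongation to prove the analyticity of invariant submanifolds in several further situations. We know of no earlier proof of the general statement.

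\subsection*{Informal outline of the proof}

By Theorem \ref{smooth} we may assume that our set is the graph $M$ of a smooth function $f$. In \cite{De} the automorphisms are shown to form a local group, and a theorem of H.~Cartan then yields an analytic vector field tangent to $M$. With large isotropy we have no such group at our disposal. Instead we construct holomorphic functions converging to $f$ by a Newton iteration, as in KAM theory.

A bounded family of holomorphic maps has small entropy, so the pigeonhole principle produces automorphisms of $M$ that are very close to the identity and move the origin in independent directions. Interpolating their iterates gives a first holomorphic approximation $F$ of $f$ on a tiny polydisc. It also gives linear differential equations which the error $f-F$ satisfies up to a holomorphic term and a much smaller remainder. Solving them improves $F$.

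There are two obstacles. First, the equations may degenerate at complex points. We use automorphisms to move the degeneracy locus, and combine the resulting equations by a division theorem. This requires the orbits of complex points to be large, and we prove that they are as part of the same induction. Second, the equations may have huge coefficients, as in $u'=i\lambda u$, whose solutions are small on the real line and large off it. We show that, unless the error is determined algebraically, such coefficients occur only along invariant closed $1$-forms. In those directions the isotropy determines the error without any integration.

\subsection*{Plan of the proof}

Theorem \ref{main} follows from Theorem \ref{smooth} and

\begin{prop}\label{smoothcase}
An analytically homogeneous $C^\infty$ submanifold of a Euclidean space is real-analytic.
\end{prop}

The proposition rests on four claims.
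\begin{itemize}
\item[\bf Claim 1] We may assume that $M$ has a transitive family of automorphisms which extend to a common complex domain and tend to the identity, and that the action on the normal bundle has a holomorphic block triangular form (Lemma \ref{baire} and Proposition \ref{prolong}).
\item[\bf Claim 2] For large $N$, the function $f$ is within $e^{-N}$ of a function $F$ that is holomorphic on a polydisc of radius at least $\exp(-(\log N)^{C})$ (Lemma \ref{first}).
\item[\bf Claim 3] The orbit of a complex point of the graph of $F$ cannot stay very close to the zero set of a holomorphic function that is not very small at $0$ (property (O) and Lemma \ref{orbits}).
\item[\bf Claim 4] If $F$ has property (O), the error $e^{-N}$ can be reduced to $e^{-3N/2}$, at the cost of a fraction $N^{-c}$ of the radius (Proposition \ref{improve}).
\end{itemize}
Property (O) passes to the new approximation and the losses of radius are summable, so Claim 4 can be iterated.

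\subsection*{Motivations and generalizations}

Theorem \ref{main} says that every locally closed orbit of a pseudogroup of real-analytic diffeomorphisms is a real-analytic submanifold. In particular, all three hypotheses on the group in \cite[Proposition 1.3]{De} can be dropped. Local closedness cannot, as $\mathbb Q\subset\R$ shows.

Zaitsev \cite{Za} proved the equivalence of several notions of local homogeneity for CR manifolds that are assumed to be real-analytic. For subsets of $\C^n$ that are homogeneous under ambient maps, this assumption is now automatic.

\begin{cor}\label{CR}
Let $Z\subset\C^n$ be locally closed, and suppose that its germs at any two points are biholomorphically equivalent. Then $Z$ is a real-analytic CR submanifold, and near each of its points it admits a transitive local action of a Lie group by CR automorphisms.
\end{cor}

The case of smooth curves in $\C$ contains \cite[Theorem 1.1]{De}. We also get a nonlinear version, in several variables, of the statement on differences $f(x+t)-f(x)$ in \cite[Corollary 1.7]{De}.

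\begin{cor}\label{funct}
Let $U\subset\R^m$ be open and $f:U\to\R^l$ continuous. Suppose that for all $a,b\in U$ we have $f(\psi(x))=G(x,f(x))$ near $a$, where $\psi$ is a germ of analytic diffeomorphism with $\psi(a)=b$, and $G(x,y)$ is analytic near $(a,f(a))$ with $\partial_yG$ invertible. Then $f$ is real-analytic.
\end{cor}

\subsection*{Organization of the paper}

Section \ref{defs} fixes the terminology and section \ref{tools} collects the estimates we need from complex analysis. Proposition \ref{smoothcase} is proved in section \ref{homo}. Theorem \ref{main} and the corollaries are deduced in section \ref{lcs}.

\section{Definitions and notation}\label{defs}

\subsection{Pseudogroups of automorphisms}
Vectors carry the maximum norm and matrices the associated operator norm. For $0<m<n$ we write $z=(x,y)\in\C^m\times\C^{n-m}$ and $\pi(z)=x$. The open polydiscs of radius $r$ about the origin are $P_r\subset\C^n$ and $D_r\subset\C^m$, and $I_r=D_r\cap\R^m$. A holomorphic map is \emph{real} if it takes real points to real points. We often write compositions as products. The letters $C,c$ denote positive constants, which may depend on the manifold under study but not on the parameters $\epsilon$ and $N$ introduced later.

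An \emph{automorphism} of $M\subset\R^n$ is a real-analytic diffeomorphism $\phi:U\to\phi(U)$ between open subsets of $\R^n$ with $\phi(M\cap U)=M\cap\phi(U)$. A \emph{pseudogroup} $\Gamma$ is a collection of automorphisms closed under restriction, composition and inversion. We write $\Gamma_0$ for the group of germs at $0$ of its elements fixing $0$. The phrase ``$\phi\in\Gamma$ is holomorphic on $P_r$'' means that $\phi$ is a holomorphic map on $P_r$ whose restriction to the real points belongs to $\Gamma$.

Suppose that near the origin $M=\{y=f(x)\}$, with $f$ smooth, $f(0)=0$ and $df(0)=0$. Put
\[
p(x)=(x,f(x)),\qquad \bar\phi=\pi\phi p,\qquad
\mathsf N_\phi=\partial_y\big[(y-f(x))\circ\phi\big]\circ p .
\]
Thus $\bar\phi$ and $\mathsf N_\phi$ describe the action of $\phi$ on $M$ and on its normal bundle. We shall use the following form of transitivity.
\begin{itemize}
\item[(T)] For each $a\in\R^m$ near $0$ there is $\phi_a\in\Gamma$ with $\phi_a(0)=p(a)$. The $\phi_a$ are holomorphic on a common polydisc, where $\phi_a\to Id$ uniformly as $a\to0$.
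\end{itemize}

\subsection{Cocycles and connections}
A function of $x$ is \emph{regular} if near $0$ it has the form $\chi(x,f(x),df(x))$, with $\chi$ holomorphic near the origin. A family of functions is \emph{uniformly regular} if this holds on a common neighborhood, with the functions $\chi$ uniformly bounded on a common domain.

Let $E$ be a finite-dimensional complex vector space. A \emph{cocycle} assigns to each $\phi\in\Gamma$ a $GL(E)$-valued function
\[
A_\phi(z)=\mathsf A(z,\phi(z),d\phi(z)),\qquad\text{with}\quad A_{\phi\psi}=(A_\phi\circ\psi)A_\psi .
\]
Here $\mathsf A$ is a fixed function, holomorphic near each point $(0,0,dh(0))$, $h\in\Gamma_0$. The cocycle is \emph{trivial} if $E=\C$ and $A_\phi=1$ for all $\phi$. Functions of $z$ are regarded as functions of $x$ by composing with $p$. For an $E$-valued function or form $u$ in the variable $x$, let
\[
T_\phi u=A_\phi^{-1}\,\bar\phi^*u,\qquad\text{so that}\quad T_\psi T_\phi=T_{\phi\psi}.
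\]
For an operator $\cQ$ we put $\cQ^\phi=T_\phi\cQ T_\phi^{-1}$. For a connection $\nabla=d+B$ this gives
\begin{equation}\label{law}
\nabla^\phi=d+B^\phi,\qquad B^\phi=A_\phi^{-1}(\bar\phi^*B)A_\phi+A_\phi^{-1}dA_\phi .
\end{equation}
The connection is \emph{invariant} if $B^\phi=B$ for all $\phi\in\Gamma$. Its curvature is $dB+B\wedge B$. By \eqref{law}, $\Gamma_0$ acts by affine maps on the finite-dimensional space of possible values $B(0)$.

\section{Estimates for holomorphic functions}\label{tools}

The first two lemmas are classical.

\begin{lemma}\label{small}
Let $G$ be holomorphic on $D_r$ with $|G|\le1$, and let $0<\theta<1/2$, $0<\mu<1$.
\begin{itemize}
\item[(a)] If $|G|\le\mu$ on $I_r$, then $|G|\le\mu^{c\theta^m}$ on $D_{(1-\theta)r}$.
\item[(b)] If $|G|\le\mu$ on $x+D_{tr}$, where $x\in D_{(1-\theta)r}$ and $0<t\le\theta$, then $|G(0)|\le\mu^{\theta/\log(2/t)}$.
\end{itemize}
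\end{lemma}
\begin{proof}
Take $r=1$. In a half disc, the harmonic measure of the diameter is at least $c\theta$ at points of modulus at most $1-\theta$. The two-constants theorem, applied to one variable at a time, gives (a). For (b), compose $G$ with a product of M\"obius maps sending $0$ to $x$ and $-x$ to $0$. This product maps $D_{t/2}$ into $x+D_t$, and Hadamard's three circles theorem applies.
\end{proof}

\begin{lemma}\label{interp}
Let $J\geq1$ be an integer, $R\geq8J$, and let $G$ be holomorphic on $D_R$ with $|G|\le1$. Then
\[
\sup_{D_1}|G|\le4^{mJ}\Big(\max_{\bj\in\{0,\dots,J\}^m}|G(\bj)|+m(4J/R)^J\Big).
\]
If $m=1$, then $|G'(0)-\sum_{j=0}^Jc_jG(j)|\le(4J/R)^J$, where the numbers $c_j$ depend only on $J$ and satisfy $\sum c_j=0$, $\sum|c_j|\le4^J$.
\end{lemma}
\begin{proof}
Let $\ell_0,\dots,\ell_J$ be the Lagrange polynomials for the nodes $0,\dots,J$. For $|s|\le1$ we have $\sum|\ell_j(s)|\le(J+1)2^J\le4^J$. When $m=1$, Hermite's remainder formula gives
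\[
\Big|G(s)-\sum G(j)\ell_j(s)\Big|\le\frac R{R-1}\Big(\frac{J+1}{R-J}\Big)^{J+1}\le(4J/R)^J .
\]
The first assertion follows by treating one variable at a time. The second follows from Cauchy's estimate, with $c_j=\ell_j'(0)$.
\end{proof}

Neishtadt \cite{Ne} showed that an analytic map near the identity is exponentially close to a flow. The device of obtaining the vector field by interpolating the iterates of the map is due to Gelfreich and Vieiro \cite{GV}, \cite{GV2}. We need the following version of their estimate, valid in any dimension.

\begin{lemma}\label{newton}
Let $g=Id+X$ be holomorphic on $P_\varrho$ with $|X|\le\tau\varrho$, and let $J,R\geq1$ satisfy $8JR\tau\le1$. Let $\gamma(s,z)$ be the polynomial in $s$ of degree at most $J$ with $\gamma(j,z)=g^{j}(z)$ for $j=0,\dots,J$. Then for $z\in P_{\varrho/2}$ and $|s|\le R$,
\[
|\gamma(s,z)-z-sX(z)|\le8JR^2\tau^2\varrho,\qquad|\gamma(s,z)-z|\le2R\tau\varrho .
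\]
\end{lemma}
\begin{proof}
Put $X^{(1)}=X$ and $X^{(j+1)}=X^{(j)}\circ g-X^{(j)}$. Shrinking the radius by $\varrho/2J$ at each step, the Schwarz lemma gives $|X^{(j)}|\le\tau\varrho(4J\tau)^{j-1}$ on $P_{\varrho/2}$ for $j\le J$. Now use Newton's formula $\gamma=z+\sum_{j=1}^J\binom sjX^{(j)}$ and the bound $|\binom sj|\le R^j$.
\end{proof}

Finally we quote a special case of Skoda's division theorem. Here $\|\cdot\|$ is the Euclidean norm.

\begin{theorem}[{\cite[Th\'eor\`eme 1]{Sko}}]\label{skoda}
Let $G=(G_1,\dots,G_l)$ be holomorphic on a polydisc $D\subset\C^m$, let $k=\min(m,l-1)$, and suppose that $\int_D\|G\|^{-4k-2}<\infty$. Then there is a holomorphic $q=(q_1,\dots,q_l)$ on $D$ with $\sum q_jG_j=1$ and $\int_D\|q\|^2\|G\|^{-4k}\le2\int_D\|G\|^{-4k-2}$.
\end{theorem}

\section{Homogeneous submanifolds}\label{homo}

Let $M_0\subset\R^{n_0}$ be an analytically homogeneous smooth submanifold of dimension $m$. We may assume $0<m<n_0$. By homogeneity it suffices to find one point at which $M_0$ is real-analytic.

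\subsection{Uniformity of the domain}

The next lemma refines the category argument of \cite[Lemma 4.2]{De}. The new point is the convergence to the identity.

\begin{lemma}\label{baire}
After an affine change of coordinates, the pseudogroup of all automorphisms of $M_0$ has property (T).
\end{lemma}
\begin{proof}
Assume $0\in M_0$ and fix a compact neighborhood $M_1$ of $0$ in $M_0$. Let $\mathcal K_k$ be the set of real holomorphic maps $\psi:P_{1/k}\to\C^{n_0}$ with $|\psi|\le k$, $|\det d\psi(0)|\geq1/k$ and $\psi(M_0\cap P_{1/k})\subset M_1$. By Montel's theorem it is a compact metrizable space. In each $\mathcal K_k$ choose countably many compact sets $\mathcal C$ which include a neighborhood basis of every point. The sets $\mathcal C(0)=\{\psi(0):\psi\in\mathcal C\}$ are compact, so their boundaries in $M_0$ are nowhere dense. By Baire's theorem some interior point $q$ of $M_1$ lies on none of these boundaries.

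Homogeneity gives $k$ and $\psi_q\in\mathcal K_k$ with $\psi_q(0)=q$. For each of the chosen neighborhoods $\mathcal C$ of $\psi_q$, the point $q$ is interior to $\mathcal C(0)$. So for $q'\in M_0$ near $q$ we can select $\psi_{q'}\in\mathcal K_k$ with $\psi_{q'}(0)=q'$ and $\psi_{q'}\to\psi_q$ as $q'\to q$. The maps $\psi_{q'}\psi_q^{-1}$ tend to the identity on a fixed complex neighborhood of $q$ and send $M_0$ into itself. By the inverse function theorem, in $\R^{n_0}$ and in $M_0$, they are automorphisms on a smaller fixed neighborhood. Move $q$ to the origin and make $T_qM_0$ horizontal.
\end{proof}

\subsection{Prolongation}

The invariant geometric structures on $M_0$ are a priori only smooth. We make them regular by adding them as coordinates. Prolongation is also used in \cite{Wi}, \cite{De} and \cite{De3}.

\begin{prop}\label{prolong}
There are a smooth graph $M=\{y=f(x)\}\subset\R^n$ with $f(0)=0$, $df(0)=0$, which a linear map sends diffeomorphically onto an open subset of $M_0$, a pseudogroup $\Gamma$ of automorphisms of $M$ with property (T), and a splitting $x=(x',x'')$, such that:
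\begin{itemize}
\item[(P1)] every $h\in\Gamma_0$ satisfies $x'\circ h=x'$;
\item[(P2)] for some regular invertible matrix $\Theta$, the matrices $(\Theta\circ\bar\phi)\,\mathsf N_\phi\,\Theta^{-1}$, $\phi\in\Gamma$, are block lower triangular, and each diagonal block is the restriction to $M$ of a cocycle.
\end{itemize}
Moreover, each of these cocycles $A$ has the following properties.
\begin{itemize}
\item[(P3)] The matrices $A_h(0)$, $h\in\Gamma_0$, span ${\rm End}(E)$. Unless $A$ is trivial, they have no common fixed vector other than $0$.
\item[(P4)] Every value $B(0)$ fixed by $\Gamma_0$ extends to an invariant connection $d+B$, and the forms $B/(1+|B(0)|)$ are uniformly regular.
\item[(P5)] The invariant connections whose curvature at $0$ lies in a given bounded set have the form $B=B_1+(\lambda\cdot dx')Id$, where $\lambda$ is a constant vector and $B_1$ belongs to a uniformly regular family.
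\end{itemize}
Either of $x'$, $x''$ may be absent.
\end{prop}

\begin{proof}
\emph{Lifting to $2$-jets.} Let $\mathbf G$ be the Lie group of $2$-jets at $0$ of diffeomorphisms of $(\R^{n_0},0)$. For an automorphism $\psi$ of $M_0$, let $j_\xi\psi\in\mathbf G$ be the jet of $\psi(\xi+\cdot)-\psi(\xi)$. Let $\mathbf H_1$ be the closure of $\{j_0h\}$, where $h$ runs over the automorphisms fixing $0$, and let $\mathbf H$ be its identity component. Since $\mathbf H$ is open in $\mathbf H_1$, the jets $j_0h$ that lie in $\mathbf H$ are dense in $\mathbf H$. Each $\psi$ lifts to the analytic map
\[
\hat\psi(\xi,\mathbf u)=(\psi(\xi),\,j_\xi\psi\cdot\mathbf u),\qquad(\xi,\mathbf u)\in\R^{n_0}\times\mathbf G/\mathbf H .
\]
We work in a product chart around $o=(0,\mathbf H)$. Let $\psi_a$ be the maps given by Lemma \ref{baire}, and put $\hat p(a)=\hat\psi_a(o)$ for small $a$.

Since $\mathbf H$ is open in $\mathbf H_1$, every automorphism $\psi$ with $\psi(0)=\psi_a(0)$ and $j_0\psi$ in a certain fixed neighborhood of the identity satisfies $\hat\psi(o)=\hat p(a)$. Apply this to $\psi_a\psi_b$, and to $h\psi_bh^{-1}$ where $h(0)=0$ and $j_0h\in\mathbf H$. We get
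\[
\hat\psi_a(\hat p(b))=\hat p(\bar\psi_a(b)),\qquad\hat h(\hat p(b))=\hat p(\bar h(b)),
\]
the first for $a,b$ in a fixed neighborhood of $0$, the second for $b$ near $0$. The map $\hat p$ is continuous at $0$, hence near $0$ by the first identity. Its image $\hat M$ is therefore locally closed and homogeneous, and so it is smooth by Theorem \ref{smooth}. The projection $\hat M\to M_0$ is equivariant, so it has constant rank. Being a homeomorphism onto an open set, it is a diffeomorphism onto that set.

Let $\hat\Gamma$ consist of the restrictions of lifts that are automorphisms of $\hat M$. It has property (T), and the jets of its isotropy group at $o$ are dense in $\mathbf H$. Choose an analytic local section $\mathbf s$ of $\mathbf G\to\mathbf G/\mathbf H$ through the identity. For $\phi=\hat\psi$ put
\[
\kappa_\phi(\xi,\mathbf u)=\mathbf s(j_\xi\psi\cdot\mathbf u)^{-1}\,j_\xi\psi\;\mathbf s(\mathbf u)\in\mathbf H .
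\]

\emph{The cocycles.} Let $\mathfrak g,\mathfrak h$ be the Lie algebras of $\mathbf G,\mathbf H$. Let $\rho$ be a composition factor of the complexification of one of the $\mathbf H$-modules $\mathfrak g/\mathfrak h$, $\R^{n_0}/T_0M_0$, or the trivial representation on $\C$. The $\mathbf G$-module $\mathfrak g$ is an extension of two tensor representations of $GL(n_0,\R)$. Hence $\rho$ is a diagonal block, in a suitable basis, of a tensor representation of the linear part of the jet. It follows that $A_\phi=\rho(\kappa_\phi)$ is a fixed analytic function of $z$, $\phi(z)$ and $d\psi(\xi)$, so it is a cocycle. Property (P3) follows from irreducibility, density and Burnside's theorem.

A value $B(0)$ fixed by the isotropy group can be transported to any $q\in\hat M$ by \eqref{law}, using any $\phi=\hat\psi\in\hat\Gamma$ with $\phi(o)=q$. The result does not depend on $\phi$, and defines an invariant $B$. The quantities entering \eqref{law} are analytic functions of $q$, $T_q\hat M$ and $j_0\psi$. Indeed, for $v\in T_o\hat M$, the vector $d\phi(o)v$ is the element of $T_q\hat M$ whose projection to $\R^{n_0}$ is prescribed by $d\psi(0)$. If $q=(\xi,\mathbf u)$, then $j_0\psi=\mathbf s(\mathbf u)\kappa_\phi(o)$. Composing $\phi$ with isotropies, we can make $\kappa_\phi(o)$ tend to the identity. In the limit, $B(q)$ is expressed as a fixed analytic function of $(q,T_q\hat M)$ and $B(0)$, affine in $B(0)$. This proves (P4). The same argument applies to invariant scalar or ${\rm End}(E)$-valued $1$-forms.

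\emph{Adding the closed forms.} Let $dS_1,\dots,dS_k$ be a basis of the real closed invariant $1$-forms on $\hat M$ near $o$, with $S(o)=0$. By invariance they are pointwise independent. Let $M$ be the graph $\{x'=S\}$ over $\hat M$, where $x'\in\R^k$ is a new variable. A germ $\phi$ of $\hat\Gamma$ at a point of $\hat M$ changes $S$ by a constant $c_\phi$, and we extend it by $x'\mapsto x'+c_\phi$. This defines $\Gamma$, which satisfies (T), (P1), (P3) and (P4). Complete $x'$ to linear coordinates $(x',x'',y)$ with $T_0M=\{y=0\}$.

The normal bundle of $M$ contains the vertical bundle of the projection to $\R^{n_0}$, and the quotient is the normal bundle of $M_0$. The section $\mathbf s$ identifies the fibers of these two bundles with $\mathfrak g/\mathfrak h\oplus\R^k$ and $\R^{n_0}/T_0M_0$, on which $\phi$ acts through $\kappa_\phi$. Bases adapted to composition series thus give analytic complex vector fields on the ambient space which frame the complexified normal bundle. Applying $dy-df\,dx$ to them, in a suitable order, gives the columns of a regular matrix $\Theta^{-1}$ as in (P2).

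\emph{Proof of (P5).} Fix one invariant connection $B_0$, if there is any. Write the others as $B=B_0+\alpha+\omega\,Id$, with $\alpha$ and $\omega$ invariant, $\alpha$ traceless and $\omega$ scalar. The traceless part of the curvature at $0$ is $(\alpha\wedge\alpha)(0)+O(1+|\alpha(0)|)$. Suppose that it stays bounded while $|\alpha(0)|\to\infty$. Then a limit $\alpha_\infty$ of $\alpha(0)/|\alpha(0)|$ is nonzero, traceless and $\mathbf H$-invariant, and $\alpha_\infty\wedge\alpha_\infty=0$. The values of $\alpha_\infty$ span a commuting space of matrices normalized by $\rho(\mathbf H)$. The connected group $\mathbf H$ fixes each of the finitely many joint eigenvalues of this space, so it preserves the joint eigenspaces. By irreducibility the matrices are scalar. Being traceless they vanish, a contradiction.

So $\alpha(0)$ is bounded, and then so is $d\omega(0)$. Since $d\omega$ is invariant, the kernel of the linear map $\omega\mapsto d\omega(0)$ consists of the closed invariant forms $\lambda\cdot dx'$. Hence $\omega$ is bounded modulo these forms.
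\end{proof}

From now on we work with $M$ and $\Gamma$. Fix a finite set $\cH\subset\Gamma_0$ containing $Id$ such that, for each of the cocycles in (P2), property (P3) holds with $h\in\cH$, and every value $B(0)$ fixed by $\cH$ is fixed by $\Gamma_0$. This is possible because the spaces involved have finite dimension. Multiplying the coordinate $x''$ by a small constant, we arrange that
\begin{equation}\label{shear}
|\partial_{x'}(x''\circ h)(0)|\le1/4\qquad(h\in\cH).
\end{equation}
After a dilation we may also assume that the $\phi_a$ are holomorphic on $P_5$, and that the functions $\mathsf A$ are holomorphic near $\overline P_5\times\overline P_5\times\{Id\}$.

\subsection{A first approximation}

The next lemma uses the classical entropy estimate for bounded holomorphic functions \cite{KT}. Let $e_1,\dots,e_m$ be the unit vectors of the $x$-axes.

\begin{lemma}\label{scale}
For every small $\epsilon=e^{-L}$ there are a number $\sigma$ with $e^{-CL^{n+1}}\le\sigma\le2\epsilon$ and maps $g_i=Id+X_i\in\Gamma$, $1\le i\le m$, holomorphic on $P_3$, such that
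\[
|X_i|\le\epsilon\ \text{ on }P_3,\qquad|X_i(0)-\sigma e_i|\le\sigma/(10m).
\]
\end{lemma}
\begin{proof}
Fix a large integer $b$, and a cube $Q\subset\R^m$ about $0$ such that $|df(a)|\le1/b$ and $\sup_{P_5}|\phi_a-Id|\le1/b$ for $a\in Q$. Truncate the Taylor series of $\phi_a$ at degree $CL$, and round its $O(L^n)$ coefficients to accuracy $e^{-C'L}$. This divides $Q$ into $e^{O(L^{n+1})}$ classes, such that $|\phi_a-\phi_{\tilde a}|\le\epsilon/2$ on $P_4$ whenever $a,\tilde a$ are in the same class.

Subdivide $Q$ repeatedly, each cube into $b^m$ equal children. If no class meets all the children of any cube of generation less than $k$, then each class meets at most $(b^m-1)^k$ of the $b^{mk}$ cubes of generation $k$. This forces $k\le CL^{n+1}$. Hence there is a cube of side $2\sigma$, with $\sigma\geq e^{-CL^{n+1}}$, all of whose children meet one class. In that class choose $a_0,\dots,a_m$ with $|a_i-a_0-\sigma e_i|\le2\sigma/b$, and put $g_i=\phi_{a_0}^{-1}\phi_{a_i}$. Then $|X_i|\le\epsilon$ on $P_3$, and
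\[
X_i(0)=\phi_{a_0}^{-1}(p(a_i))-\phi_{a_0}^{-1}(p(a_0))=\sigma e_i+O(\sigma/b).
\]
For large $b$ this gives the second estimate, and also $\sigma\le2\epsilon$.
\end{proof}

Put $R=\epsilon^{-1/10}$ and choose an integer $1\le J\le R$. Let $\gamma_i$ interpolate the iterates of $g_i$ as in Lemma \ref{newton}, and let
\[
\Phi(s,z)=\gamma_1(s_1,\gamma_2(s_2,\dots\gamma_m(s_m,z)\dots)).
\]
Thus $\Phi(\bj,\cdot)=g_1^{j_1}\cdots g_m^{j_m}\in\Gamma$ for $\bj\in\{0,\dots,J\}^m$. We have
\begin{align}
|\Phi(s,z)-z|&\le\epsilon^{1/2}&&\text{on }D_R\times P_1,\label{far}\\
\Big|\Phi(s,z)-z-\sum s_iX_i(0)\Big|&\le C\epsilon^{1/5}\sigma&&\text{on }D_R\times P_{\sigma R}.\label{near}
\end{align}
For \eqref{far}, apply Lemma \ref{newton} with $\varrho=3$, $\tau=\epsilon$. For \eqref{near}, apply it with $\varrho=\sigma\epsilon^{-1/2}$, $\tau=2\epsilon^{1/2}$, noting that $|X_i-X_i(0)|\le C\epsilon^{1/2}\sigma$ on $P_\varrho$. Finally, define
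\[
U_i(z)=\pi\,\partial_{s_i}\Phi(0,z),\qquad\mathsf U=(U_1,\dots,U_m),\qquad\Delta=\det\mathsf U .
\]
By \eqref{far}, \eqref{near} and Cauchy's estimate,
\begin{equation}\label{det}
|\mathsf U|\le1\text{ and }|\Delta|\le1\text{ on }P_1,\qquad|\Delta(0)|\geq(\sigma/2)^m\geq e^{-L^{n+2}}.
\end{equation}

\begin{lemma}\label{first}
Let $N$ be a large integer. Make the construction above with $\epsilon=N^{-50}$ and $J=2N^4$, and put $r=\sigma N^4/4$, so that $e^{-C(\log N)^{n+1}}\le r\le1/N$.
\begin{itemize}
\item[(a)] There is a real holomorphic $F$ on $D_r$ with $|f-F|\le e^{-N}$ on $I_r$, and $\sup|dF|\to0$ as $N\to\infty$.
\item[(b)] For each $a$ in a fixed neighborhood of $0$ there is a holomorphic $F_a$ on $a+D_{r/2}$ with $|dF_a|\le1$ and $\|f-F_a\|_{C^1(a+I_{r/4})}\le e^{-N/3}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $z_*=g_m^{-N^4}\cdots g_1^{-N^4}(0)\in M$. Then $|z_*|\le C\sigma N^4$, and $\Phi(s,z_*)=0$ for $s=(N^4,\dots,N^4)$. Since $X_i(0)=g_i(0)\in M$, its $y$-component is $O(\sigma^2)$. By \eqref{near} and the inverse function theorem, the image of $\Phi(\cdot,z_*)$ contains the graph of a real holomorphic $F$ over $D_{10r}$, with $F(0)=0$ and $dF=o(1)$. The points $\Phi(\bj,z_*)$ lie both on $M$ and on this graph. So every point of $I_{2r}$ is within distance $\sigma$ of a zero of $w=f-F$.

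To prove (a), dilate the coordinates so that $r=1$. Then $w=o(1)$ on $I_3$, and each point of $I_2$ is within $4N^{-4}$ of a zero of $w$. Put $\mu(t)=\sup_{I_t}|w|$ and $\vartheta=1/(4N)$. We claim that
\begin{equation}\label{markov}
\sup_{I_t}|dw|\le CN^2\mu_*,\qquad\text{where }\mu_*=\mu(t+\vartheta)+e^{-2N},\quad1\le t\le3/2 .
\end{equation}
Let $x\in I_t$, let $\tilde x$ be real with $|\tilde x-x|\le\vartheta/4$, and let $\phi=\phi_{\tilde x}\phi_x^{-1}$, written in the dilated coordinates. By (T), $d\phi=Id+o(1)$ on $P_{10}$. The function
\[
H(\xi,v)=\big[(y-F(x))\circ\phi\big](\xi,F(\xi)+v)
\]
is holomorphic and bounded for $|\xi-x|<1$, $|v|<1$. It satisfies $\partial_vH=Id+o(1)$ and
\begin{equation}\label{Heq}
w(\bar\phi(\xi))=H(\xi,w(\xi)).
\end{equation}
Hence $|H(\xi,0)|\le3\mu_*$ for real $\xi$ with $|\xi-x|\le\vartheta/4$. On this cube $H(\cdot,0)$ is within $e^{-2N}$ of its Taylor polynomial of degree $N$ at $x$. Bernstein's inequality on the coordinate lines through $x$ gives $|\partial_\xi H(x,0)|\le CN^2\mu_*$. The same bound holds for $\partial_\xi H(x,w(x))$, since $|w(x)|\le\mu_*$. Differentiating \eqref{Heq} at $x$, we find
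\[
|dw(\tilde x)-dw(x)|\le\tfrac12|dw(x)|+CN^2\mu_* .
\]
Integrate $dw$ along a segment of length $\vartheta/4$ starting at $x$, in a direction where $dw(x)$ attains its norm. This gives $\vartheta|dw(x)|/8\le2\mu_*+C\vartheta N^2\mu_*$, which proves \eqref{markov}.

Integrating from a nearby zero of $w$, we deduce that
\[
\mu(t-\vartheta)\le CN^{-2}\big(\mu(t+\vartheta)+e^{-2N}\big).
\]
Starting from $\mu(3/2)\le1$, after $N$ steps we get $\mu(1)\le e^{-N}$. This proves (a).

For (b), return to the original coordinates. The image under $\phi_a$ of the graph of $F$ over $D_r$ contains the graph of a function $F_a$ over $a+D_{r/2}$, with $|dF_a|\le1$ and $|f-F_a|\le Ce^{-N}$ at real points. The second derivatives of $f-F_a$ are $O(1/r)$ on $a+I_{r/4}$, and interpolation gives the $C^1$ bound.
\end{proof}

\subsection{Orbits of complex points}

Let $\eta>0$ be a small constant, to be fixed in section \ref{secimp}. The integer $N$ is always large, depending on $\eta$. Put
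\[
\beta=\frac1{20(n+2)}\le\frac1{80},\qquad\theta=N^{-\beta/(2m)} .
\]
An \emph{approximation of order $N$} is a pair $(r,F)$, with $F$ real and holomorphic on $D_r$, such that
\[
e^{-(\log N)^{n+2}}\le r\le\eta,\qquad|f-F|\le e^{-N}\text{ on }I_r,\qquad|dF|\le\eta-1/N\text{ on }D_r .
\]
Given such a pair, write $D^k=D_{(1-k\theta)r}$, $I^k=D^k\cap\R^m$ and
\[
p^\flat(x)=(x,F(x)),\qquad\phi^\flat=\pi\phi p^\flat,\qquad\Lambda(x,y)=y-F(x),\qquad b_\phi=\Lambda\phi p^\flat .
\]
Call $g\in\Gamma$ \emph{small} if it is holomorphic on $P_{2(1-\theta)r}$ and satisfies $|g-Id|\le r/N$, $|dg-Id|\le1/N$ there. For small $g$, the function $b_g$ is holomorphic and bounded by $1$ on $D^1$, and $|b_g|\le Ce^{-N}$ on $I^1$ because $g$ preserves $M$. By Lemma \ref{small}(a),
\begin{equation}\label{almost}
|b_g|\le\exp(-N^{9/10})\quad\text{on }D^2 .
\end{equation}
So the complex graph of $F$ is almost invariant. We measure the size of the orbits of its points in two ways. The first is suited to the induction, the second to applications.
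\begin{itemize}
\item[(O)] Let $N^{1/30}\le K\le N^{1/10}$, and let $G$ be holomorphic on $P_1$ with $|G|\le1$ and $|G(0)|\geq e^{-K}$. For every $x\in D_r$ there is $g\in\Gamma$, holomorphic on $P_{2r}$ with $|g|\le1/2$ and $|dg-Id|\le1/2$, such that $|G(gp^\flat(x))|\geq(1+1/N)e^{-K^2}$.
\item[(S$_K$)] Let $G$ be holomorphic on $D_r$ with $|G|\le1$ and $|G(0)|\geq e^{-2K}$. For every $x\in D^2$ there is a small $g$ such that $|G(g^\flat(x))|\geq4e^{-K^2}$.
\end{itemize}
Suppose that (S$_K$) holds with $1\le K\le N^{1/3}$, and let $G$ be holomorphic on $P_1$ with $|G|\le1$, $|G(0)|\geq e^{-K}$. Applying (S$_K$) to $G\circ p^\flat$ and using \eqref{almost}, we see that
\begin{equation}\label{StoO}
\text{for every $x\in D^2$ there is a small $g$ with }|G(gp^\flat(x))|\geq3e^{-K^2}.
\end{equation}

\begin{lemma}\label{grid}
Let $(r,F)$ be an approximation of order $N$, and let $K_*\geq\log N$. Suppose that for every $x\in D^2$ there is a holomorphic map $\Psi:D_{N^2}\to\C^n$ such that
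\begin{itemize}
\item $\Psi(0)=p^\flat(x)$ and $|\Psi-\Psi(0)|\le r/N$;
\item for each $\bj\in\{0,\dots,N\}^m$, $\Psi(\bj)=g_\bj p^\flat(x)$ with $g_\bj$ small;
\item $|d\Psi(0)v|\geq e^{-K_*}|v|$ for all $v\in\C^m$.
\end{itemize}
Then (S$_K$) holds for $K_*\theta^{-2}\le K\le N^{1/3}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{interp} with $R=N^2$ and $J=\lceil K^2/(10m)\rceil\le N^{2/3}$. It shows that a holomorphic function which is bounded by $1$ on $D_{N^2}$, and by $4e^{-K^2}$ at the points $\bj$, is bounded on $D_1$ by
\[
4^{mJ}(4e^{-K^2}+mN^{-J})\le e^{-K^2/2}.
\]
By \eqref{almost} this applies to $\Lambda\Psi$, so $|d(\Lambda\Psi)(0)|\le e^{-K^2/2}$. Since $|dF|\le1$, it follows that $|d(\pi\Psi)(0)v|\geq\frac12e^{-K_*}|v|$. As $\pi\Psi$ is bounded by $1$, the inverse function theorem shows that $\pi\Psi(D_1)$ contains $x+D_t$, where $t=ce^{-2K_*}\le\theta$.

Let $G$ be as in (S$_K$), and suppose that $|G(g_\bj^\flat(x))|<4e^{-K^2}$ for all $\bj$. The same bound then applies to $G\pi\Psi$, so $|G|\le e^{-K^2/2}$ on $x+D_{tr}$. Lemma \ref{small}(b) gives
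\[
|G(0)|\le\exp(-c\theta K^2/K_*)\le\exp(-cK/\theta)<e^{-2K},
\]
a contradiction.
\end{proof}

\begin{lemma}\label{orbits}
\begin{itemize}
\item[(a)] For every large $N$ there is an approximation of order $N$ with property (O).
\item[(b)] Property (O) implies (S$_K$) for $N^{1/10}\le K\le N^{1/3}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take $r$, $F$ and $\Phi$ from Lemma \ref{first}, and let $\Psi(s)=\Phi(s,p^\flat(x))$. Here $R=N^5$ and $r/N=\sigma N^3/4$. By \eqref{near} and Cauchy's estimate, the hypotheses of Lemma \ref{grid} hold with $g_\bj=\Phi(\bj,\cdot)$ and $K_*=C(\log N)^{n+1}$. Since $\theta^{-2}\le N^{1/80}$, we get (S$_K$) for $N^{1/30}\le K\le N^{1/3}$. By \eqref{StoO}, the pair $((1-2\theta)r,F)$ has property (O).

(b) Let $K_0=N^{1/30}$. Construct $\Phi$ and $\Delta$ with $L=K_0^{1/(n+2)}$ and $J=N$. Then $R\geq N^2$ and $\epsilon^{1/2}=o(\theta r/N)$. Let $x\in D^2$. By \eqref{det} and (O) there is $g$ as in (O) with $|\Delta(gp^\flat(x))|\geq e^{-K_0^2}$. The map $g$ is injective on $P_{2r}$, and $g(z+P_t)\supset g(z)+P_{t/2}$ whenever $z+P_t\subset P_{2r}$. So by \eqref{far} the maps $g^{-1}\Phi(s,g(\cdot))$, $s\in D_R$, are defined on $P_{(2-\theta)r}$ and lie within $2\epsilon^{1/2}$ of the identity. In particular they are small elements of $\Gamma$ for $s\in\{0,\dots,N\}^m$. Lemma \ref{grid} applies to
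\[
\Psi(s)=g^{-1}\Phi(s,gp^\flat(x))
\]
with $K_*=2K_0^2$, and $K_*\theta^{-2}\le2N^{1/15+1/80}\le N^{1/10}$.
\end{proof}

\begin{lemma}\label{divide}
Assume (O). Let $N^{1/10}\le K\le N^{1/3}$, and let $G$ be holomorphic on $D_r$ with $|G|\le1$ and $|G(0)|\geq e^{-2K}$. Then there are finitely many small maps $g$ and holomorphic functions $q_g$ such that
\[
\sum_gq_g\cdot(G\circ g^\flat)=1,\qquad\sum_g\sup|q_g|\le e^{CK^2}\qquad\text{on }D^3 .
\]
\end{lemma}
\begin{proof}
For small $g$, the function $G\circ g^\flat$ is bounded by $1$ on $D^1$, so its Lipschitz constant on $D^2$ is at most $C/(\theta r)\le e^{K^2}$. Apply (S$_K$) at the points of an $e^{-2K^2}$-net of $D^2$. We obtain at most $e^{CK^2}$ small maps with $\max_g|G\circ g^\flat|\geq e^{-K^2}$ on $D^2$. Theorem \ref{skoda} gives functions $q_g$ with $L^2(D^2)$ norms at most $e^{CK^2}$, and the mean value inequality bounds them on $D^3$.
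\end{proof}

\subsection{Improvement of the approximation}\label{secimp}

\begin{prop}\label{improve}
If $\eta$ is small enough, there is an integer $k\geq2$ with the following property. For large $N$ and every approximation $(r,F)$ of order $N$ satisfying (O), there is a real holomorphic $F_+$ on $D^k$ with
\[
|F_+-F|\le\exp(-N^{9/10})\text{ on }D^k,\qquad|f-F_+|\le e^{-3N/2}\text{ on }I^k .
\]
\end{prop}

\begin{proof}
\emph{Conventions.} Estimates are for $N\to\infty$, uniformly in $(r,F)$ and in the elements of $\Gamma$ that occur. Functions are defined on $I^k$ or $D^k$, and we increase $k$ without notice, a bounded number of times. We shall meet finitely many uniformly regular families, whose domains and bounds do not depend on $N$ or $\eta$. We take $\eta$ so small that $(x,F(x),dF(x))$, $x\in D_r$, stays well inside these domains.

Write $u=O^*(e^{-tN})$ if $\|u\|_{C^l}\le e^{-tN+o(N)}$ for each fixed $l$. All functions below are $O^*(1)$, by the smoothness of $f$ and Cauchy's estimates, because $1/(\theta r)=e^{o(N)}$. In view of the interpolation inequality
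\[
\|u\|_{C^j}\le C_lr^{-j}\|u\|_{C^0}^{1-j/l}\|u\|_{C^l}^{j/l},
\]
it is therefore enough to check an $O^*$ estimate for $l=0$. In particular $w=f-F=O^*(e^{-N})$.

A holomorphic function on $D^k$ is \emph{moderate} if it is bounded by $\exp(CN^{1-\beta})$. A \emph{coefficient} is a function $\chi=\chi^\flat+O^*(e^{-N})$ on $I^k$ with $\chi^\flat$ moderate. The members of our uniformly regular families are coefficients, with $\chi^\flat$ obtained by substituting $F$ for $f$. For small $g$, so are $\chi\circ\bar g$, $d\bar g$, $A_g^{\pm1}$ and $\mathsf N_g$. For the first three we may use the bounded functions $\chi^\flat\circ g^\flat$, $dg^\flat$ and $A_g^{\pm1}\circ p^\flat$.

For $u_1,u_2=O^*(e^{-N})$ we write
\[
u_1\equiv u_2\quad\text{if}\quad u_1-u_2=v+O^*(e^{-2N})\ \text{ with $v$ moderate.}
\]
In this case $v=O^*(e^{-N})$ at real points. Consequently $\equiv$ is preserved by multiplication by coefficients and by composition with $\bar g$, for small $g$. It is also preserved by differentiation, by integration along rays, and by linear combinations whose weights have moderate total size. Finally, $\chi u\equiv\chi^\flat u$ for every $u=O^*(e^{-N})$.

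It suffices to prove that $w\equiv0$. Indeed, let $w=v+O^*(e^{-2N})$ with $v$ moderate. Replacing $v(x)$ by $\frac12(v(x)+\overline{v(\bar x)})$, we may take $v$ real. Since $|v|\le2e^{-N}$ on $I^k$, Lemma \ref{small}(a) gives
\[
|v|\le\exp(CN^{1-\beta}-cN^{1-\beta/2})\le\exp(-N^{9/10})
\]
on $D^{k+1}$, and we put $F_+=F+v$.

\medskip
\emph{Step 1: linearization.} Let $g$ be small. Since $p^\flat=p-(0,w)$, Taylor's formula gives
\[
b_g=w\circ g^\flat+(y-f(x))\circ gp^\flat=w\circ\bar g-\mathsf N_gw+O^*(e^{-2N}).
\]
As $b_g$ is holomorphic and bounded, $w\circ\bar g\equiv\mathsf N_gw$. Split $\Theta w$ into blocks according to (P2). We prove by induction that each block is $\equiv0$. So let $u$ be a block, with cocycle $A$, and assume that the preceding blocks are $\equiv0$. Then
\begin{equation}\label{inv}
T_gu\equiv u\qquad\text{for every small }g .
\end{equation}
We also need this relation for $h\in\cH$, along the slice $x''=0$. By (P1) and \eqref{shear}, if $\eta$ is small, $h^\flat(x',0)$ has the form $(x',x'')$ with $|x''|\le r/2$. So $h^\flat$ maps the slice of each $D^k$ into $D^k$, and the same computation gives
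\begin{equation}\label{iso}
u(\bar h(x',0))\equiv(A_hu)(x',0)\qquad(h\in\cH).
\end{equation}

\medskip
\emph{Step 2: differential equations for $u$.} Put $K_1=N^{1/10}$. Construct $g_i$, $\gamma_i$, $U_i$ and $\Delta$ with $L=N^{2\beta}$ and $J=\lceil N^{1-\beta}\rceil$. By \eqref{det}, $|\Delta(0)|\geq e^{-K_1}$. Note that $1/\epsilon=e^{o(N)}$, while $\epsilon$ is smaller than $\exp(-(\log N)^C)$ for every fixed $C$.

We have $A_{g_i}=Id+O(\epsilon)$ on $P_2$. Apply Lemma \ref{newton} to the map $(z,\mathsf M)\mapsto(g_i(z),\mathsf MA_{g_i}(z)^{-1})$ near $(0,Id)$. We obtain a holomorphic matrix $\mathsf M_i(s,z)=Id+O(\epsilon^{1/2})$, for $|s|<R$ and $z\in P_1$, with $\mathsf M_i(j,z)=A_{g_i^j}(z)^{-1}$ for $0\le j\le J$. Put $V_i=\partial_s\mathsf M_i(0,\cdot)$, and define operators on $E$-valued functions of $x$ by
\[
\cL_iv=dv(U_i)+V_iv .
\]
Fix a small $r_0>0$, and take $\eta<r_0$. Let $\mathcal S$ be the set of the products $\psi h$, where $h\in\cH$, and either $\psi\in\cH$ or $\psi=\phi_a$ with $a\in I_{r_0}$. We claim that
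\begin{equation}\label{ode}
\cL_i^\phi u\equiv0\qquad(\phi\in\mathcal S).
\end{equation}

Let $x\in I^1$, $a=\bar\phi(x)$ and $v=T_\phi^{-1}u$. Recall that $u$ is a block of $\Theta(f-F)$. So $v(\xi)$ is a function of $(\xi,f(\xi),df(\xi))$ which is holomorphic and bounded by $C$ within distance $c\theta r$ of $(a,f(a),df(a))$. In it we replace $f$ by the function $F_a$ of Lemma \ref{first}(b), taken with $9N$ in place of $N$. This gives a holomorphic $\tilde v$, bounded by $C$ on $a+D_{2\epsilon^{1/2}}$, with $v-\tilde v=O^*(e^{-3N})$ at the real points of this polydisc. Apply Lemma \ref{interp} to
\[
s\mapsto\mathsf M_i(s,p(a))\,\tilde v\big(\pi\gamma_i(s,p(a))\big).
\]
The derivative of this function at $0$ is $\cL_i\tilde v(a)$, and its value at $j$ is $T_{g_i}^j\tilde v(a)$. Since $(4J/R)^J\le e^{-3N}$ and $4^J=e^{o(N)}$, we get $\cL_iv(a)=\sum c_jT_{g_i}^jv(a)+O(e^{-2N})$. That is,
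\[
\cL_i^\phi u=\sum_{j=0}^Jc_j\,T_{\phi^{-1}g_i^j\phi}\,u+O^*(e^{-2N}).
\]
The maps $\phi^{-1}g_i^j\phi$ are within $C\epsilon^{1/2}$ of the identity on a fixed polydisc, so they are small. Also $\sum c_j=0$, and $\sum|c_j|$ is moderate. Thus \eqref{ode} follows from \eqref{inv}.

Suppose that $A$ is trivial. Then $V_i=0$, so $\Delta\,du\equiv0$ by Cramer's rule. Applying $T_g$ and \eqref{inv}, we get $(\Delta^\flat\circ g^\flat)\,du\equiv0$ for all small $g$. Lemma \ref{divide}, with $G=\Delta^\flat$ and $K=K_1$, gives $du\equiv0$. Integration along rays gives $u\equiv u(0)\equiv0$. From now on we assume that $A$ is not trivial.

\medskip
\emph{Step 3: algebraic relations.} For an operator $\cQ v=dv(U)+Vv$, put
\[
\nu(\cQ)=\Delta\,\cQ-\sum_i(\mathsf U^{\rm adj}U)_i\,\cL_i ,
\]
where $\mathsf U^{\rm adj}$ is the adjugate matrix. This operator has order zero, so it is a matrix function. Let $\cQ$ range over
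\begin{equation}\label{list}
\cL_i^h\quad(h\in\cH),\qquad\cL_i^{\phi_a}\quad(a\in I_{r_0}),\qquad[\cL_i,\cL_j].
\end{equation}
Since $U_i$ and $V_i$ are holomorphic and bounded by $1$ on $P_1$, the matrices $\nu(\cQ)^h$, $h\in\cH$, are uniformly regular. By \eqref{ode} they satisfy $\nu(\cQ)^hu\equiv0$.

Put $K_2=N^{3/10}$, and suppose that $|\nu(\cQ)(0)|\geq e^{-K_2}$ for some $\cQ$ in \eqref{list}. We have $\nu(\cQ)^h(0)=A_h(0)^{-1}\nu(\cQ)(0)A_h(0)$, and the $A_h(0)$ span ${\rm End}(E)$. Hence
\[
\max_{h\in\cH}|\nu(\cQ)^h(0)v|\geq ce^{-K_2}|v|\qquad(v\in E).
\]
So the matrix obtained by stacking the $\nu(\cQ)^h$ has a maximal minor $\delta$ with $|\delta(0)|\geq e^{-CK_2}$, and $\delta u\equiv0$. By \eqref{inv}, $(\delta^\flat\circ g^\flat)u\equiv0$ for all small $g$. Lemma \ref{divide}, with $G=\delta^\flat/C$ and $K=N^{1/3}$, gives $u\equiv0$.

We are left with the case in which
\begin{equation}\label{tiny}
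|\nu(\cQ)(0)|<e^{-K_2}\qquad\text{for all $\cQ$ in \eqref{list}.}
\end{equation}

\medskip
\emph{Step 4: an invariant connection.} On a neighborhood of $0$ where $\Delta\neq0$, define a connection $\nabla=d+B$ by $B(U_i)=V_i$, so that $\cL_i=\nabla_{U_i}$. Then $|B(0)|\le e^{CK_1}$ and $\nu(\cQ)=\Delta\cdot(V-B(U))$. We use \eqref{tiny} for the three kinds of operators in turn.

For $\cQ=\cL_i^h$ it gives $|B^h(0)-B(0)|\le e^{-K_2+CK_1}$, $h\in\cH$. The equations $B^h(0)=B(0)$ form a finite affine system that does not depend on $N$. Since they can be satisfied up to an error that is as small as we please, the system is consistent, and the distance to its solution set is at most $C$ times the error. By the choice of $\cH$ and (P4), there is an invariant connection $\nabla^*=d+B_*$ with
\[
|B_*(0)-B(0)|\le e^{-K_2+CK_1},
\]
and the forms $e^{-CK_1}B_*$ are uniformly regular.

Write $\cL_i=\nabla^*_{U_i}+\zeta_i$, where $\zeta_i=V_i-B_*(U_i)$. Let $U,V$ be the coefficients of $\cQ=\cL_i^{\phi_a}$. Since $\nabla^*$ is invariant,
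\[
(V-B_*(U))(0)=A_{\phi_a}(0)^{-1}\zeta_i(a)A_{\phi_a}(0).
\]
So \eqref{tiny} gives $|\zeta_i|\le e^{-K_2+CK_1}$ on $I_{r_0}$. The $C^2$ norm of $\zeta_i$ there is at most $e^{CK_1}$, whence $|d\zeta_i(0)|\le e^{-K_2/3}$.

Finally, $\nu([\cL_i,\cL_j])$ is $\Delta$ times the curvature of $\nabla$ evaluated on $(U_i,U_j)$. So this curvature is at most $e^{-K_2+CK_1}$ at $0$. Since $(B-B_*)(U_i)=\zeta_i$, the $1$-jets of $B$ and $B_*$ at $0$ differ by at most $e^{-K_2/3+CK_1}$. Thus the curvature of $\nabla^*$ at $0$ has norm at most $1$. By (P5),
\begin{equation}\label{split}
B_*=B_1+(\lambda\cdot dx')Id,
\end{equation}
with $B_1$ in a fixed uniformly regular family.

\medskip
\emph{Step 5: integration.} By \eqref{ode} and Cramer's rule,
\[
\Delta\nabla^*u\equiv\zeta u,\qquad\zeta=-\sum_i\zeta_i\,(\mathsf U^{\rm adj}dx)_i .
\]
The form $\zeta^\flat$ is bounded by $e^{CK_1}$ on $D^1$ and by $e^{-K_2/2}$ on $I^1$. As $\theta^mK_2=N^{3/10-\beta/2}$, Lemma \ref{small}(a) gives $|\zeta^\flat|\le\exp(-N^{1/4})$ on $D^2$. For small $g$, the operator $T_g$ commutes with $\nabla^*$, so \eqref{inv} yields
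\[
(\Delta^\flat\circ g^\flat)\,\nabla^*u\equiv A_g^{-1}(\bar g^*\zeta)A_g\,u\equiv\zeta_gu,
\]
where $\zeta_g$ is holomorphic and $|\zeta_g|\le C\exp(-N^{1/4})$. Combine these relations by Lemma \ref{divide}, with $G=\Delta^\flat$ and $K=K_1$. The weights have total size at most $\exp(CN^{1/5})$. Hence $\nabla^*u\equiv\tilde\zeta u$, with $\tilde\zeta$ holomorphic and $|\tilde\zeta|\le1$.

The vector $\lambda$ in \eqref{split} may be large, but it does not affect the derivatives in $x''$. So $d_{x''}u\equiv\Omega u$, where $\Omega$ is holomorphic and bounded by a constant independent of $N$ and $\eta$. Variation of constants along the rays $t\mapsto(x',tx'')$ gives
\begin{equation}\label{transport}
u(x',x'')\equiv Y(x',x'')\,u(x',0),
\end{equation}
where $Y$ is holomorphic and $|Y-Id|\le C\eta$.

Evaluate \eqref{transport} at $\bar h(x',0)$, whose first component is $x'$ by (P1), and compare with \eqref{iso}. We obtain
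\[
(Y\circ h^\flat-A_h\circ p^\flat)\,u\equiv0\quad\text{on the slice }x''=0,\qquad h\in\cH .
\]
Stacked together, these matrices differ by $O(\eta)$ from the constant matrix $(Id-A_h(0))_{h\in\cH}$, which is injective by (P3). For small $\eta$ they therefore have a bounded holomorphic left inverse. Hence $u(x',0)\equiv0$, and $u\equiv0$ by \eqref{transport}.

This completes the induction on the blocks. So $\Theta w\equiv0$, and therefore $w\equiv0$.
\end{proof}

\subsection{Real-analyticity of homogeneous submanifolds}

\begin{proof}[Proof of Proposition \ref{smoothcase}]
Let $(r,F)$ be an approximation of large order $N$ with property (O). Take $F_+$ and $k$ from Proposition \ref{improve}, and put
\[
N_+=\lfloor3N/2\rfloor,\qquad r_+=(1-(k+1)\theta)r .
\]
Then $r_+\geq r/2\geq\exp(-(\log N_+)^{n+2})$, and Cauchy's estimate gives $|dF_+-dF|\le1/N-1/N_+$ on $D_{r_+}$. So $(r_+,F_+)$ is an approximation of order $N_+$.

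We check that it has property (O). Let $N_+^{1/30}\le K\le N_+^{1/10}$, let $G$ be as in (O), and let $x\in D_{r_+}$. There is a map $g$, of the kind required on $P_{2r_+}$, with
\[
|G(g(x,F(x)))|\geq(1+1/N)e^{-K^2}.
\]
For $K\le N^{1/10}$ this is property (O) of $(r,F)$. For larger $K$ it follows from Lemma \ref{orbits}(b) and \eqref{StoO}. Replacing $F$ by $F_+$ changes the left side by at most $C\exp(-N^{9/10})$, which is less than $(1/N-1/N_+)e^{-K^2}$. This proves (O).

Starting from Lemma \ref{orbits}(a), we obtain approximations $(r_j,F_j)$ whose orders $N_j$ grow geometrically. Since $\sum N_j^{-\beta/(2m)}<\infty$, the radii decrease to a limit $r_\infty>0$. The $F_j$ converge uniformly on $D_{r_\infty}$ to a holomorphic function, which equals $f$ on $I_{r_\infty}$. So $M$ is real-analytic near $0$. A linear map sends $M$ diffeomorphically onto an open subset of $M_0$, so $M_0$ is real-analytic at one point, and hence at all points.
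\end{proof}

\section{Locally closed subsets}\label{lcs}

\begin{proof}[Proof of Theorem \ref{main}]
A real-analytic submanifold can be straightened analytically near each of its points, so it is analytically homogeneous. Conversely, let $Z$ be locally closed and analytically homogeneous. Its intersection with a coordinate chart has the same two properties. By Theorem \ref{smooth}, applied for every $k$, this intersection is a $C^\infty$ submanifold. By Proposition \ref{smoothcase} it is real-analytic. Homogeneity makes the dimension constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CR}]
By Theorem \ref{main}, $Z$ is a real-analytic submanifold. The dimension of its complex tangent spaces is constant by homogeneity, so it is a CR submanifold, and all its germs are CR-equivalent. By \cite[Theorem 1.4]{Za}, if the germs of a real-analytic CR manifold at all points near $p$ are CR-equivalent to its germ at $p$, then a Lie group acts locally and transitively by CR automorphisms on a neighborhood of $p$.
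\end{proof}

\begin{proof}[Proof of Corollary \ref{funct}]
The graph of $f$ is locally closed, and it is homogeneous under the maps $(x,y)\mapsto(\psi(x),G(x,y))$. By Theorem \ref{main} it is a real-analytic submanifold. Its projection to $U$ is an analytic homeomorphism, and has constant rank because it is equivariant. The projection is therefore an analytic diffeomorphism, and its inverse is $x\mapsto(x,f(x))$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{De} G. Della Sala, \emph{Curves homogeneous under analytic transformations}, arXiv:1602.02525.

\bibitem{De2} G. Della Sala, \emph{Nowhere-analytic smooth curves with non-trivial analytic isotropy}, Mathematika \textbf{66} (2020).

\bibitem{De3} G. Della Sala, \emph{Prolongation of diffeomorphisms and smoothness of invariant submanifolds}, Riv. Mat. Univ. Parma \textbf{11} (2020), 99--122.

\bibitem{GV} V. Gelfreich and A. Vieiro, \emph{Interpolating vector fields for near identity maps and averaging}, Nonlinearity \textbf{31} (2018); arXiv:1711.01983.

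\bibitem{GV2} V. Gelfreich and A. Vieiro, \emph{On exponentially accurate approximation of a near the identity map by an autonomous flow}, arXiv:2411.03188.

\bibitem{KT} A. N. Kolmogorov and V. M. Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk \textbf{14} (1959), no.~2, 3--86.

\bibitem{Ne} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. \textbf{48} (1984), 133--139.

\bibitem{RSS} D. Repov\v s, A. B. Skopenkov and E. V. \v S\v cepin, \emph{$C^1$-homogeneous compacta in $\R^n$ are $C^1$-submanifolds of $\R^n$}, Proc. Amer. Math. Soc. \textbf{124} (1996), 1219--1226.

\bibitem{Sko} H. Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{5} (1972), 545--579.

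\bibitem{Sk} A. Skopenkov, \emph{A characterization of submanifolds by a homogeneity condition}, Topology Appl. \textbf{154} (2007), 1894--1897; arXiv:math/0606470.

\bibitem{Wi} A. Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque \textbf{358} (2013), 75--165; arXiv:0809.4862.

\bibitem{Za} D. Zaitsev, \emph{On different notions of homogeneity for CR-manifolds}, Asian J. Math. \textbf{11} (2007), 331--340; arXiv:math/0608300.

\end{thebibliography}

\end{document}
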